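# Knots with the same exterior

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge 3$ there are inequivalent smooth knots $S^n\subset S^{n+2}$ with diffeomorphic exteriors. Together with theorems of Gordon and Gordon–Luecke, this shows that $n$-knots are determined by their exteriors only when $n=1$. The examples remain inequivalent after connect-sum with any knot, and their differences span a free direct summand of infinite rank in the group-completion of the monoid of long knots. For $n\ge 50$ a second construction gives such pairs with infinite cyclic knot group, whose exteriors have $r$-connected universal covers for some $r\ge (n-10)/3$. By theorems of Farber and Richter there are no such pairs when $r\ge n/3$. That bound is shown to be exactly sharp in infinitely many dimensions.

## 1 Introduction

Gordon and Luecke proved that a knot in $S^3$ is determined by its exterior [GL]. For knotted $n$-spheres in $S^{n+2}$ with $n\ge 2$, an exterior belongs to at most two knots, up to homeomorphism (Gluck [Gl], Browder [Br], Lashof and Shaneson [LS]). Whether two really occur in every dimension is a problem going back to these papers. Gordon found examples for $n=2$ [Go]. Cappell and Shaneson found examples for a few small $n$, using torus bundles [CS2]. Their method needs integer matrices which have been found only in small sizes. Suciu used frame-spinning to settle the dimensions $n\equiv 3,4 \pmod 8$ [Su]. To the author's knowledge the general case has remained open, and all earlier examples have non-cyclic knot group.

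This paper gives examples in all dimensions, and locates the connectivity at which they cease to exist. The starting point is Budney's survey of the spaces of long knots [Bu, Section 5]. There the space of classical long knots is described by decomposing knot exteriors, and the structure of the connect-sum monoid in higher dimensions, and of its group-completion, is posed as a question. Theorem 1.2 shows that neither can be read off from exteriors.

**Definition 1.1.**

- An *$n$-knot* is a smooth submanifold of $S^{n+2}$ diffeomorphic to $S^n$. Its *exterior* is the complement of an open tubular neighbourhood.
- Two knots are *equivalent* if a homeomorphism of $S^{n+2}$ carries one to the other. No condition is put on orientations.
- A knot with exterior $X$ is *$r$-simple* if $\pi_iX\cong\pi_iS^1$ for $i\le r$.
- $\mathcal K_{n+2,n}$ is the space of smooth embeddings $\mathbb R^n\to\mathbb R^{n+2}$ that are standard outside a cube. Connect-sum makes $\pi_0\mathcal K_{n+2,n}$ a commutative monoid. A parametrised $n$-knot determines an element of it.
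- $\{X,Y\}$ is the group of stable maps, $\pi^s_kX=\{S^k,X\}$ and $\pi_s^kX=\{X,S^k\}$. The stable Hopf map is $\eta$.
- The *product* $xy\in\{X,Y\wedge Z\}$ of $x\in\{X,Y\}$ and $y\in\{X,Z\}$ is formed with the diagonal of $X$.
- Throughout, $n\ge3$, $m=n+2$ and $q=\lfloor m/2\rfloor$.

**Theorem 1.2.** *For every $n\ge3$ there are $n$-knots $K_k,K_k^*$ and homomorphisms $\nu_k\colon\pi_0\mathcal K_{n+2,n}\to\mathbb Z$, for $k=1,2,\dots$, such that:*

1. *$K_k$ and $K_k^*$ have diffeomorphic exteriors.*
2. *$\nu_k(J)$ depends only on the equivalence class of $J$, and vanishes for all but finitely many $k$.*
3. *$\nu_l(K_k)=0$ and $\nu_l(K_k^*)=\delta_{kl}$.*

*Thus $K_k\# L$ and $K_k^*\# L$ are inequivalent for every $n$-knot $L$. The differences $[K_k^*]-[K_k]$ form a basis for a direct summand of the group-completion of $\pi_0\mathcal K_{n+2,n}$.*

In the other direction, sufficiently simple knots are determined by their exteriors. Levine proved this for odd-dimensional simple knots [Le]. In high dimensions, Farber proved it for $r$-simple knots with $3r\ge n+1$ [Fa], and Richter extended it to $3r\ge n$ [Ri].

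**Theorem 1.3.** *There are inequivalent $r$-simple $n$-knots with diffeomorphic exteriors in each of the following cases:*

1. *$n\ge50$ and $r=\lceil (n-10)/3\rceil$.*
2. *$n=3r+2$, where $r\ge15$ and $r\equiv 0,1,2$ or $7\pmod 8$.*

These knots have group $\mathbb Z$. By Richter's theorem, $r$ cannot be increased in case (2), and cannot be increased by more than $3$ in case (1).

Section 2 translates the problem into one about closed manifolds with the homology of $S^1\times S^{n+1}$. It then constructs such manifolds, with prescribed maps to mapping tori.

Section 3 proves Theorem 1.2. The knots are distinguished by the homotopy types of their $3$-fold branched covers.

Section 4 proves Theorem 1.3. Here the fundamental group gives no information. It is replaced by six stable classes on a cyclic cover, and five products of these classes, with each class occurring in two products. Changing the classes multiplies the resulting invariant by a square. Passing to the other knot multiplies it by the fifth power of a non-square.

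Section 5 lists some questions that remain.

## 2 Basic relations between knots and closed manifolds

This section describes the two knots associated to a closed manifold, and proves the existence result used for both theorems.

**Definition 2.1.** A *knot manifold* is a closed oriented smooth $m$-manifold $M$ with the integral homology of $S^1\times S^{n+1}$, together with an embedded circle that normally generates $\pi_1M$.

The circle has two oriented tubular neighbourhoods $\varphi,\varphi^*\colon S^1\times D^{n+1}\to M$, which have the same image and differ by the generator of $\pi_1SO_{n+1}$. Let $X$ be the closure of the complement of this image. Surgery on $\varphi$ or $\varphi^*$ gives a homotopy sphere $X\cup D^2\times S^n$.

Make each of these standard by a connect-sum with its inverse, performed in the interior of $X$. This does not change the diffeomorphism type of $X$, since $X$ has boundary. The spheres $0\times S^n$ are then two knots $K,K^*\subset S^m$ with diffeomorphic exteriors.

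Let $u\colon M\to S^1$ have degree one on the circle. Let $c,c^*\colon M\to S^{n+1}$ be the Pontryagin–Thom collapses of $\varphi,\varphi^*$. The map $(u,c)\colon M\to S^1\times S^{n+1}$ is a homology isomorphism, hence a stable equivalence. So for simply connected $Z$, every element of $\{M,Z\}$ can be written uniquely as
$$\lambda\circ c+\lambda'\circ uc,\qquad \lambda\in\pi^s_{n+1}Z,\quad \lambda'\in\pi^s_{n+2}Z. \tag{1}$$
The product $uc\colon M\to S^m$ has degree $\pm1$, and $uu=0$ since $S^1\to S^1\wedge S^1$ is null-homotopic. Twisting the framing of a circle adds a Hopf map on the top cell, so
$$c^*=c+\eta\circ uc,\qquad uc^*=uc. \tag{2}$$

**Lemma 2.2.** *If $K$ and $K^*$ are equivalent, there is a homeomorphism $h$ of $M$ with $u\circ h=\pm u$ and $c^*\circ h=\pm c$ as stable maps.*

*Proof.* Locally flat submanifolds of co-dimension two in manifolds of dimension at least five have normal bundles that are unique up to ambient isotopy [KS]. So the equivalence can be assumed to be an $O_2$-bundle map on $D^2\times S^n$. As $\pi_nO_2=0$, it can be assumed to be a product $g\times h_0$, with $g\in O_2$ and $h_0$ a homeomorphism of $S^n$. Restrict the equivalence to the exteriors. Extend it over $S^1\times D^{n+1}$ by the product of $g$ with the cone on $h_0$. The result satisfies $h\circ\varphi=\varphi^*\circ(g\times\operatorname{cone}h_0)$. ∎

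The next proposition belongs to the homology surgery theory of Cappell and Shaneson [CS1]. The use of perfect groups in its last step follows Hausmann and Vogel's work on homology spheres [Hau, HV]. A proof is given because the target is not a Poincaré complex.

**Proposition 2.3.** *Let $Z$ be a finite connected based complex with perfect fundamental group, and let $t\colon Z\to Z$ be a based cellular homotopy-equivalence. Let $B$ be the mapping torus of $t$, and $S^1\subset B$ the circle traced by the base-point. Suppose that:*

- *$S^1$ normally generates $\pi_1B$.*
- *$t_*-1$ is invertible on $\tilde H_iZ$ for $i\le q+1$.*
- *$w\in\pi^s_{n+1}Z$ is fixed by $t$.*

*Then there is a stably framed knot manifold $M$ and a $(q-1)$-connected map $f\colon M\to B$ which is an isomorphism on $\pi_1$ and carries the circle to $S^1$. The transverse pre-image of a fibre $Z\subset B$ is a framed manifold representing $w$.*

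*Proof.* By the Wang sequence, there is a framed bordism class of $B$ in dimension $m$ whose intersection with a fibre is $w$, and whose image in the framed bordism of $S^1$ is zero. Every representative $f\colon M\to B$ of this class has the last property.

By surgery below the middle dimension, assume $f$ is $q$-connected [Wa, Theorem 1.2]. Put $\pi=\pi_1B$ and $R=\pi_{q+1}(f)$. Choose an embedded circle in $M$ corresponding to $S^1$. The hypotheses give $H_iB\cong H_iS^1$ for $i\le q+1$. Therefore $H_iM\cong H_iS^1$ for $i<q$, and the relative Hurewicz theorem gives
$$R\otimes_{\pi}\mathbb Z\cong H_{q+1}(f)\cong H_qM. \tag{3}$$
By Poincaré duality, it remains to kill $H_qM$ without creating lower homology.

*The case $m=2q+1$.* Framed surgery on the circle gives a $(q-1)$-connected framed manifold $M'$ with $\pi_qM'=H_qM$. Kervaire and Milnor show that such a manifold is turned into a homotopy sphere by a sequence of framed surgeries on $q$-spheres [KM, Sections 5–6].

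By (3), the first of these spheres is homotopic in $M'$ to an embedded sphere which lies in $M$, misses the circle, and is null-homotopic in $B$. For $q\ge2$, homotopic embeddings of $S^q$ in a simply connected $(2q+1)$-manifold are isotopic [Hae]. So the surgery can be performed on $M$, and $f$ extends over its trace. The new map is again $q$-connected, so the argument can be repeated until $H_qM=0$.

*The case $m=2q$.* Here $q\ge3$. Let $W$ be a framed null-bordism of $M$ over $S^1$. By interior surgery, make $W\to S^1$ $q$-connected. Then $\pi_qW$ is finitely generated over $\mathbb Z[\pi_1W]$.

Represent generators by disjoint embedded copies of $S^q\times D^{q+1}$, join them to $M$ by thickened arcs, and remove them from $W$. This adds summands $S^q\times S^q$ to $M$, on which $f$ is taken to be constant. The bordism class of $f$ and the connectivity of both maps are preserved. The new $\pi_qW$ is generated by spheres in these summands, so $R\to\pi_qW$ is onto.

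Since $H_qW=\pi_qW\otimes_\pi\mathbb Z$, it follows that $H_i(W,M)=0$ for $i\le q$. By duality $H_{q+1}W=0$, the group $H_qW$ is free, and
$$L=\ker(H_qM\to H_qW)\cong H_{q+1}(W,M)\cong H^qW.$$
Thus $L$ is a direct summand of half rank in $H_qM$. By (3) and right exactness of the tensor product, a basis of $L$ lifts to elements $e_1,\dots,e_k$ of $\ker(R\to\pi_qW)$.

The $e_i$ determine framed immersed spheres in $M$, with intersection and self-intersection numbers over $\mathbb Z\pi$ [Wa, Theorems 1.1 and 5.2]. These spheres bound immersed discs in $W$, whose double arcs pair off the double points in $M$. So all these numbers vanish over $\mathbb Z[\pi_1W]$. They are therefore represented by elements of the ideal
$$I=\ker(\mathbb Z\pi\to\mathbb Z[\mathbb Z]).$$
Since $\pi_1Z$ is perfect, $I=I^2$. So each number is a sum of terms $a\bar b$ with $a,b\in I$.

Consider such a term in the number belonging to $e_i$ and $e_j$, where $i\le j$. Add to $M$ a new summand $S^q\times S^q$ with hyperbolic basis $e,e'$. Add $ae$ to $e_i$, and subtract $be'$ from $e_j$. This cancels the term. It changes neither the other numbers nor the integral homology classes of the $e_i$.

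Once all terms are cancelled, the Whitney trick represents the $e_i$ by disjoint embedded framed spheres. Their classes form a basis of a Lagrangian summand of the unimodular form on $H_qM$. Surgery on them gives a manifold with the homology of $S^1\times S^{n+1}$. The trace is obtained from the new manifold by attaching $q$-cells. So the new map is $(q-1)$-connected, and is an isomorphism on $\pi_1$. ∎

## 3 Branched covers and the connect-sum monoid

This section proves Theorem 1.2. The additive invariants are defined first, and then the knots are constructed. The underlying idea, that an aspherical space can detect the twist in the framing of a circle, is present in the work of Gordon [Go], Cappell and Shaneson [CS2] and Plotnick [Pl]. Here the aspherical space is not required to be a manifold.

Let $V$ be a closed connected spin $m$-manifold. A class $x\in\pi_s^{n+1}V$ is dual to a normally framed $1$-manifold, which has a spin bordism class $e(x)\in\mathbb Z_2$. The number $e(x)$ is an invariant of the spin bordism class of $(V,x)$. Changing the spin structure by $a\in H^1(V;\mathbb Z_2)$ adds $\langle a\cup x,[V]\rangle$ to it.

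There is an exact sequence
$$0\to H^m(V;\mathbb Z_2)\to\pi_s^{n+1}V\to H^{n+1}(V;\mathbb Z). \tag{4}$$
The first map takes the generator to a Hopf map on the top cell. It is injective because $e$ is non-zero on that class. By (4), a degree one map of such spin manifolds is injective on $\pi_s^{n+1}$.

For a knot $J$, let $V(J)$ be the $3$-fold cyclic cover of $S^m$ branched along $J$. It is spin, since an odd cover of a bounding spin circle bounds. Also $V(J\# J')\cong V(J)\# V(J')$.

By the theorems of Grushko and Kurosh, $\Pi=\pi_1V(J)$ is the free product of a free group and finitely many non-trivial freely indecomposable groups $A_i\not\cong\mathbb Z$. The subgroups $A_i$ are unique up to order and conjugacy. Restriction gives an isomorphism
$$\pi_s^{n+1}B\Pi\cong\bigoplus_i\pi_s^{n+1}BA_i .$$
This splitting depends only on the conjugacy classes of the $A_i$, so it is canonical.

**Definition 3.1.** Given a group $A$, let $\nu_A(J)$ be the number of indices $i$ such that $A_i\cong A$ and the summand $\pi_s^{n+1}BA_i$ has non-zero image in $\pi_s^{n+1}V(J)$.

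**Lemma 3.2.** *$\nu_A(J)$ depends only on the equivalence class of $J$, and $\nu_A(J\# J')=\nu_A(J)+\nu_A(J')$.*

*Pro.* The number is a homotopy invariant of $V(J)$. The indecomposable factors for $J\# J'$ are those for $J$ together with those for $J'$. Classes belonging to a factor of the first kind are pulled back along the collapse $V(J)\# V(J')\to V(J)$, which is injective on $\pi_s^{n+1}$. The same holds for factors of the second kind. ∎

*Proof of Theorem 1.2.* The finite form of the Kan–Thurston theorem says that every finite connected complex receives a map from a finite aspherical complex which is an isomorphism on homology and is onto on $\pi_1$ [KT, Ma]. Choose such a map $x\colon T\to S^{n+1}$. The group $G=\pi_1T$ is perfect and non-trivial. Put $A=G\times G\times G$. As a direct product of non-trivial groups, it is freely indecomposable.

Let $Z=T\times T\times T$, and let $t$ permute the factors cyclically. Killing the generator of $\mathbb Z$ in $A\rtimes\mathbb Z$ identifies three commuting copies of $G$. The quotient is abelian and perfect, so it is trivial. Also $\tilde H_iZ=0$ for $i\le n$, and $q+1\le n$.

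Let $w$ be the sum of the images of a generator of $\pi^s_{n+1}T\cong\mathbb Z$ under the three inclusions $T\to Z$. Proposition 2.3 gives a knot manifold $M$, and hence two knots $K,K^*$.

The $3$-fold cyclic cover $M_3$ of $M$ maps to $Z\times S^1$ by an isomorphism on $\pi_1$. Let $x_1,x_2,x_3\in\pi_s^{n+1}Z$ be the pull-backs of $x$. The pull-back of $u$ to $M_3$ is dual to three copies of a manifold representing $w$. So
$$\langle u\cup x_i,[M_3]\rangle=\pm3. \tag{5}$$

The manifold $M_3$ has two spin structures, which differ by $u$. The deck group has odd order, so it fixes both. It permutes the $x_i$ transitively. By (5), all three numbers $e(x_i)$ equal $0$ for one spin structure, and all three equal $1$ for the other.

Up to homeomorphism, $V(K)$ and $V(K^*)$ are obtained from $M_3$ by surgery on the lifts of $\varphi$ and $\varphi^*$. These lifts are different framings, as $3$ is odd. So the two traces extend different spin structures of $M_3$. The map to $Z=BA$ extends over both traces, and classifies the fundamental groups of $V(K)$ and $V(K^*)$. After naming the knots suitably, $e(x_i)=0$ on $V(K)$ and $e(x_i)=1$ on $V(K^*)$. Thus $\nu_A(K^*)=1$.

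Since $A$ is perfect, $H^{n+1}(V(K);\mathbb Z)=0$. So by (4) the $x_i$ vanish on $V(K)$. Stably, $Z$ is a wedge of three $(n+1)$-spheres, which carry the $x_i$, and of spheres of dimension greater than $m$. Hence all of $\pi_s^{n+1}BA$ vanishes on $V(K)$, and $\nu_A(K)=0$.

Finally, apply the Kan–Thurston theorem to a finite acyclic complex that is not simply connected, and wedge $T$ with any number of copies of the result. By Grushko's theorem the ranks of the resulting groups $A$ are unbounded. Choose infinitely many of them that are pairwise non-isomorphic. The corresponding knots and homomorphisms satisfy (1)–(3). The map $(\nu_k)$ from the group-completion to $\bigoplus_k\mathbb Z$ takes the differences $[K_k^*]-[K_k]$ to the standard basis, which gives the direct summand. ∎

## 4 Knots with infinite cyclic group

This section proves Theorem 1.3. The input is a supply of elements $\alpha$ in the homotopy groups of spheres with $\eta\alpha\neq0$. Non-trivial composites with $\eta$ also drive Suciu's construction [Su]. Here they serve to tie together the two cells of a mapping cone.

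**Definition 4.1.** An integer $p$ is *admissible* for $n$ if $s=n-2p\ge2$, and there is a suspension $\alpha\in\pi_{p+s}S^p$ such that $\eta\alpha\neq0$ stably. Given such an $\alpha$, put
$$p'=n+1-p,\qquad C=S^p\cup_\alpha e^{p'}.$$
The complex $C$ is a suspension. Let $\iota\colon S^p\to C$ be the inclusion and $\tau\colon C\to S^{p'}$ the collapse.

**Lemma 4.2.**

1. *The degrees of $g\in\{C,C\}$ on the two cells have the same residue $\kappa(g)\in\mathbb Z_2$.*
2. *For $g'\in\{\Sigma C,C\}$ there is a $\theta(g')\in\mathbb Z_2$ such that $g'\circ\Sigma\iota=\theta(g')\,\iota\circ\eta$ and $\tau\circ g'=\theta(g')\,\eta\circ\Sigma\tau$.*
3. *The maps $1\wedge\tau$ and $\tau\wedge1$ induce the same homomorphism $\ell\colon\pi^s_{n+2}(C\wedge C)\to\pi^s_{p+1}C=\mathbb Z_2$.*
4. *There is a class $\delta\in\pi^s_{n+1}(C\wedge C)$ of degree $\pm1$ on both $(n+1)$-cells.*

*Proof.* As $s\ge2$, the groups $\pi^s_{p+1}C$ and $\{\Sigma C,S^{p'}\}$ have order two. Their generators are $\iota\circ\eta$ and $\eta\circ\Sigma\tau$. So $g'$ extends to a map of cofibre sequences which is $\theta\eta$ on the bottom cell and $\theta'\eta$ on the top cell. Compatibility with the attaching maps gives $(\theta+\theta')\eta\alpha=0$, which proves (2). In the same way, the two degrees of $g$ satisfy $(\kappa-\kappa')\alpha=0$. Multiplying by $\eta$ proves (1).

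The $(n+3)$-skeleton of $C\wedge C$ is $S^{2p}$ with two $(n+1)$-cells, each attached by $\pm\alpha$. So for $k\le n+2$ the image of $\pi^s_k(C\wedge C)$ in $\pi^s_k(S^{n+1}\vee S^{n+1})$ is the kernel of $(\pm\alpha,\pm\alpha)$. This proves (3) and (4). ∎

**Theorem 4.3.** *Let $p_1,p_2,p_3$ be admissible for $n$, and suppose that*
$$p_1+p_2+p_3=n+1,\qquad p_i+3\le q\le 2p_i-2\quad(i=1,2,3).$$
*Then there are inequivalent $(\min p_i-1)$-simple $n$-knots with diffeomorphic exteriors.*

The proof has three parts: the construction of a knot manifold, the definition of an invariant, and a lemma showing that the invariant is nearly independent of choices.

### The construction

Let $\omega_k$ be a primitive $k$th root of unity, and put
$$\chi_1=\omega_3\omega_5^{-1},\qquad\chi_2=\omega_5\omega_7^{-1},\qquad\chi_3=\omega_7\omega_3^{-1}.$$
Their product is $1$, and their orders are $(N_1,N_2,N_3)=(15,35,21)$. Let $\mathcal O$ be the localisation of $\mathbb Z[\omega_{105}]$ at a prime above $2$, and let $\mathbb F$ be its residue field.

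Put $H_i=\mathbb Z[t]/\Phi_{N_i}(t)$, where $\Phi_N$ is the cyclotomic polynomial. No $N_i$ is a prime power, so $\Phi_{N_i}(1)=1$ and $t-1$ is invertible on $H_i$. The module $H_i\otimes\mathcal O$ has a basis of eigenvectors
$$v_\chi=\sum_{k=0}^{N_i-1}\chi^{-k}t^k,\qquad tv_\chi=\chi v_\chi,$$
indexed by the primitive $N_i$th roots of unity $\chi$. Define
$$b_i=\sum_{\chi}\frac{v_\chi\otimes v_{\bar\chi}}{1-\chi},\qquad \gamma=\sum_\sigma v_{\sigma\chi_1}\otimes v_{\sigma\chi_2}\otimes v_{\sigma\chi_3}.$$
The first sum is over the primitive $N_i$th roots, and the second is over the Galois group of $\mathbb Q(\omega_{105})$. Both have algebraic integer coefficients and are Galois invariant. So $b_i\in H_i\otimes H_i$ and $\gamma\in H_1\otimes H_2\otimes H_3$. Both are fixed by the diagonal action of $t$.

Let $C_i$ and $\delta_i$ be the complex and the class associated to $p_i$. Let $Y_i$ be a wedge of copies of $C_i$ indexed by a basis of $H_i$. As $C_i$ is a suspension, $Y_i$ has a self-map $t$ given stably by the matrix of $t$ on $H_i$. It is a homotopy-equivalence by Whitehead's theorem.

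Put $Y=Y_1\vee Y_2\vee Y_3$. Let $Z=J_3Y$ be the third stage of the James construction, with the induced map $t$. For $k=2,3$ the stable splitting of a product gives natural stable maps $Y^{\wedge k}\to Y^k\to Z$. Let $w\in\pi^s_{n+1}Z$ be the sum of the images of the four classes
$$b_i\otimes\delta_i\in\pi^s_{n+1}(Y_i\wedge Y_i),\qquad \gamma\in H_1\otimes H_2\otimes H_3=\pi^s_{n+1}(Y_1\wedge Y_2\wedge Y_3).$$
It is fixed by $t$.

The space $Z$ is $(\min p_i-1)$-connected. Since $q+1<2\min p_i$, its reduced homology in degrees at most $q+1$ consists of the modules $H_i$, in degrees $p_i$. So Proposition 2.3 applies, and gives a knot manifold $M$ and a map $f\colon M\to B$. The associated knots $K,K^*$ are $(\min p_i-1)$-simple. It remains to show that they are inequivalent.

### The invariant

Let $\hat M$ and $\hat B$ be the $105$-fold cyclic covers. Let $t$ also denote the generating deck transformation corresponding to $t\colon Z\to Z$. From now on, all groups of stable maps are tensored with $\mathcal O$. The functions $\kappa,\theta,\ell$ extend linearly, and take values in $\mathbb F$.

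Call the six numbers $\chi_i,\bar\chi_i$ *labels*. For $\chi\in\{\chi_i,\bar\chi_i\}$ write $C_\chi=C_i$ and $p_\chi=p_i$.

**Definition 4.4.** A *system* is a family $x=(x_\chi)$, indexed by the labels, with
$$x_\chi\in\{\hat M,C_\chi\},\qquad x_\chi\circ t=\chi\, x_\chi.$$
Its *five products* are
$$x_{\chi_1}x_{\bar\chi_1},\quad x_{\chi_2}x_{\bar\chi_2},\quad x_{\chi_3}x_{\bar\chi_3},\quad x_{\chi_1}x_{\chi_2}x_{\chi_3},\quad x_{\bar\chi_1}x_{\bar\chi_2}x_{\bar\chi_3}.$$

Each product $Q$ is invariant under $t$. As $105$ is a unit in $\mathcal O$, the transfer shows that $Q$ is pulled back from a unique class on $M$. Write this class as $\lambda\circ c+\lambda'\circ uc$, as in (1).

For the double products, $\ell$ was defined in Lemma 4.2. For the triple products, let $\ell$ be the isomorphism $\pi^s_{n+2}(C_1\wedge C_2\wedge C_3)\cong\mathbb F$ given by $\eta$ on the bottom cell. Define
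$$\langle Q\rangle=\ell(\eta\lambda)+\ell(\lambda')\,\varepsilon\ \in\ \mathbb F[\varepsilon]/(\varepsilon^2),\qquad \Delta(x,c)=\prod_Q\langle Q\rangle,$$
where $Q$ runs over the five products.

By (2), using $c^*$ in place of $c$ replaces $\lambda'$ by $\lambda'+\eta\lambda$. This multiplies each $\langle Q\rangle$ by $1+\varepsilon$, so
$$\Delta(x,c^*)=(1+\varepsilon)^5\Delta(x,c)=(1+\varepsilon)\Delta(x,c). \tag{6}$$

**Lemma 4.5.** *There is a system $x$ for which $\Delta(x,c)$ is a unit.*

*Proof.* The composite $J_3Y\to\Omega\Sigma Y\to\Omega^\infty\Sigma^\infty Y$ gives a stable map $\xi\colon Z\to Y$ that commutes with $t$. Let $\xi_\chi\in\{Z,C_\chi\}$ be its $v_\chi$-coordinate. Then $\xi_\chi\circ t=\chi\xi_\chi$. In particular $\xi_\chi$ is fixed by $t^{105}$, so it extends over $\hat B$ by the Wang sequence. Project an extension to the $\chi$-eigenspace, and pull it back to $\hat M$. This defines $x_\chi$.

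Let $Q$ be one of the five products, and evaluate $uQ$ on the framed fundamental class of $\hat M$. Since $uu=0$, the result is $\pm105\lambda$. On the other hand, $u$ is dual to $105$ copies of a framed manifold representing $w$. So $\pm\lambda$ is the value on $w$ of the corresponding product of the $\xi_\chi$.

On $Y^k$ the map $\xi$ is the sum of the $k$ projections. The product of a projection with itself is zero, as $Y$ is a suspension. So on the summand $Y^{\wedge k}$, the $l$-fold product of $\xi$ is zero if $l\neq k$. If $l=k$ it is the sum of all permutations of the factors.

For the triple products, $\pm\lambda$ is therefore the corresponding coefficient of $\gamma$, which is $1$. For the double products,
$$\pm\lambda=\frac{\delta_i}{1-\chi_i}+\frac{\delta_i'}{1-\bar\chi_i},$$
where $\delta_i'$ is $\delta_i$ followed by the switch of factors. Thus
$$\ell(\eta\lambda)=\frac1{1-\chi_i}+\frac1{1-\bar\chi_i}=1.$$
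All five numbers $\langle Q\rangle$ have constant term $1$. ∎

**Lemma 4.6.** *If $\Delta(x,c)$ is a unit, then $\Delta(x',c)\in\mathbb F\cdot\Delta(x,c)$ for every system $x'$.*

*Proof.* Work in the $\mathcal O$-linear stable category of finite complexes, with images of idempotents adjoined. Since $\mathcal O$ is flat over $\mathbb Z$, the Atiyah–Hirzebruch spectral sequence applies in this category. In particular, homology isomorphisms are invertible.

*Step 1: splitting an eigen-summand.* Fix a label $\chi$, and write $C=C_\chi$ and $p=p_\chi$. Let $P$ be the stable summand of $\hat M$ on which $t$ acts by $\chi$. The claim is that
$$(x_\chi,\,ux_\chi)\colon P\to C\vee\Sigma C$$
has a section.

Let $\lambda$ be the first coefficient of $x_\chi x_{\bar\chi}$. Since $\ell(\eta\lambda)\ne0$, Lemma 4.2(3) shows that $\lambda$ has unit degree on both $(n+1)$-cells of $C\wedge C$. So $\lambda$ is a Spanier–Whitehead duality.

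Evaluate the product of $(x_\chi,ux_\chi)$ and $(x_{\bar\chi},ux_{\bar\chi})$ on the fundamental class. This gives a map
$$S^m\to(C\vee\Sigma C)\wedge(C\vee\Sigma C).$$
Its component in $\Sigma C\wedge\Sigma C$ is zero, and its two mixed components are $\pm105\lambda$. So it too is a duality. Its adjoint is an equivalence which factors through $(x_\chi,ux_\chi)$. This proves the claim, and gives a splitting
$$P\simeq C\vee\Sigma C\vee E.$$

*Step 2: the remainder lies near the middle dimension.* The map $\hat M\to\hat B$ is $(q-1)$-connected, and $\chi$ occurs exactly once as an eigenvalue on $H_1\oplus H_2\oplus H_3$. So in degrees at most $q-2$, the homology of $P$ consists of one copy of $\mathcal O$ in each of the degrees $p$ and $p+1$.

The same holds for $\bar\chi$. By Poincaré duality, the cohomology of $P$ in degrees at least $m-q+2$ consists of one copy of $\mathcal O$ in each of the degrees $p'$ and $p'+1$. Here $p'\ge m-q+2$ because $q\ge p+3$.

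All four groups are accounted for by $C\vee\Sigma C$. Hence $E$ has no homology in degrees at most $q-2$, and no cohomology in degrees at least $p'$.

Say that a stable map on $\hat M$ has *filtration $k$* if it vanishes on the $(k-1)$-skeleton. Filtrations add under products, and a map of filtration $n+3$ is zero. By the splitting,
$$x'_\chi=g_\chi\circ x_\chi+g'_\chi\circ ux_\chi+y_\chi, \tag{7}$$
where $g_\chi\in\{C,C\}$, $g'_\chi\in\{\Sigma C,C\}$, and $y_\chi$ factors through $E$. Therefore $\tau\circ y_\chi=0$, and $y_\chi$ has filtration $q-1\ge p_\chi+2$.

*Step 3: comparing the products.* Substitute (7) into a triple product. Every map to $C_\chi$ has filtration $p_\chi$. So a term containing some $y_\chi$ has filtration $p_1+p_2+p_3+2=n+3$, and vanishes.

For a double product, $\langle Q\rangle$ depends only on $(1\wedge\tau)\circ Q$. After applying $1\wedge\tau$, terms with $y_{\bar\chi}$ in the second place vanish. Terms with $y_\chi$ in the first place have filtration $(p+2)+p'=n+3$, so they vanish too.

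Thus the $y_\chi$ can be ignored. A triple product factors through the bottom cell of its target, and so does $(1\wedge\tau)\circ Q$ for a double product. So the maps $g_\chi$ and $g'_\chi$ enter only through their effect on a bottom or a top cell. By Lemma 4.2, this effect is given by $\kappa(g_\chi)$ and $\theta(g'_\chi)$ in either case.

Using $uu=0$ and $uQ=\pm\lambda\circ uc$, the product $Q'$ of $x'$ corresponding to $Q$ satisfies
$$\langle Q'\rangle=\langle Q\rangle\prod_{\chi\text{ in }Q}\bigl(\kappa(g_\chi)+\theta(g'_\chi)\,\varepsilon\bigr).$$
Each label occurs in exactly two of the five products, and $\mathbb F$ has characteristic two. Therefore
$$\Delta(x',c)=\Delta(x,c)\prod_\chi\kappa(g_\chi)^2. \qquad∎$$

*Proof of Theorem 4.3.* Let $x$ be the system of Lemma 4.5. Suppose $K$ and $K^*$ are equivalent. Lift the homeomorphism of Lemma 2.2 to a homeomorphism $\hat h$ of $\hat M$. It conjugates $t$ to $t$ or to $t^{-1}$. Put $x'_\chi=x_\chi\circ\hat h$ in the first case, and $x'_\chi=x_{\bar\chi}\circ\hat h$ in the second. Then $x'$ is a system.

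Conjugating the labels interchanges the two triple products, and switches the factors in each double product. By Lemma 4.2(3), this does not affect $\Delta$. Signs do not affect it either. Since $u\circ h=\pm u$ and $c^*\circ h=\pm c$, equation (6) gives
$$\Delta(x',c)=\Delta(x,c^*)=(1+\varepsilon)\Delta(x,c).$$
This contradicts Lemma 4.6. ∎

### The dimensions

**Lemma 4.7.** *Let $p\ge14$ and $s=n-2p$. If $7\le s<2p-4$ and $s\equiv0,1,2$ or $7\pmod8$, then $p$ is admissible for $n$.*

*Proof.* It suffices to find $\alpha$ in the stable $s$-stem which has $\eta\alpha\ne0$ and desuspends to $S^{p-1}$.

If $s\equiv7$ or $0$, let $\alpha$ be the image under the $J$-homomorphism of a generator of $\pi_sSO$. Composition with $\eta$ takes this generator to the generator of $\pi_{s+1}SO=\mathbb Z_2$, on which $J$ is injective [Ad]. Barratt and Mahowald proved that $\pi_sSO_k\to\pi_sSO$ is onto for $k\ge13$ and $s<2k-2$ [BM]. Taking $k=p-1$ gives the desuspension.

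If $s=8i+1$ or $8i+2$, let $\alpha$ be Adams's element $\mu_{8i+1}$ or $\eta\mu_{8i+1}$ respectively. It is known that $\eta^2\mu_{8i+1}\neq0$; see [Ad] and [Ra, Section 5.3]. The element $\mu_{8i+1}$ is the composite of three maps: the inclusion of the bottom cell of a mod $2$ Moore space, the $i$th iterate of the Adams self-map, and an extension of $\eta$. By Freudenthal's theorem the Adams map exists with target $S^{10}\cup_2e^{11}$. So both elements desuspend to $S^9$. ∎

*Proof of Theorem 1.3.* For (2), take $p_1=p_2=p_3=r+1$. Then $s=r$, and the hypotheses of Lemma 4.7 and Theorem 4.3 hold.

For (1), the integers $p$ with $n-2p\equiv0,1,2$ or $7\pmod 8$ form a set $\{a,a+1\}+4\mathbb Z$. After changing $a$ by a multiple of $4$, write
$$n+1=3a+4k+l,\qquad 0\le k\le2,\quad 0\le l\le3.$$
Start with $(a,a,a)$. Add $4$ to the last $k$ entries, and add $1$ to the first $l$ entries. The resulting integers $p_1,p_2,p_3$ lie in the above set, have sum $n+1$, and differ from each other by at most $4$. Therefore
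$$\frac{n-7}3\le p_i\le\frac{n+9}3 .$$
For $n\ge50$ these bounds imply
$$p_i\ge14,\qquad 7\le n-2p_i<2p_i-4,\qquad p_i+3\le q\le2p_i-2.$$
So Lemma 4.7 and Theorem 4.3 apply, and $\min p_i-1\ge(n-10)/3$. ∎

## 5 Questions

This section records what the results leave open.

For $n\ge 50$, let $r(n)$ be the largest $r$ for which there are inequivalent $r$-simple $n$-knots with diffeomorphic exteriors. Theorem 1.3 and Richter's theorem give
$$\frac{n-10}{3}\le r(n)<\frac n3 .$$
They also give $r(n)=(n-2)/3$ when $n\equiv 2,5,8$ or $23\pmod{24}$. The congruence conditions come only from Lemma 4.7. The triple products in Section 4 require $n\ge3r+2$, while Richter's theorem covers $n\le3r$.

**Question 5.1.**

- Is every $r$-simple $(3r+1)$-knot determined by its exterior?
- Is $r(n)=\lfloor (n-2)/3\rfloor$ for all large $n$?
- What is the least $n$ for which some $n$-knot with group $\mathbb Z$ is not determined by its exterior?

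Theorem 1.2 exhibits a summand of the group-completion asked about in [Bu], but does not determine the whole group. Its invariants use the fundamental group, so they vanish on the knots of Section 4.

**Question 5.2.**

- Do the pairs of Theorem 1.3 remain distinct in the group-completion of $\pi_0\mathcal K_{n+2,n}$?
- Can they be chosen in the image of the graphing map $\pi_1\mathcal K_{n+1,n-1}\to\pi_0\mathcal K_{n+2,n}$ of [Bu], for some choice of base-point?
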